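\documentclass[english]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{mathtools,amsmath,amsthm,amssymb}
\usepackage{babel}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\one}{\boldsymbol{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\oX}{\overline{X}}
\newcommand{\uX}{\underline{X}}
\newcommand{\oa}{\overline{\alpha}}
\newcommand{\ua}{\underline{\alpha}}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\title{A $t^{5/6}$ delay in accelerating invasions with nonlocal competition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents{}

\begin{abstract}
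We study the nonlocal cane toads equation. It describes a population structured by position and motility, in which all individuals at a given position compete. The motility is unbounded, so that the invasion accelerates. We prove that every level of the total population between $0$ and $1$ advances as
\[
\alpha t^{3/2}-\beta t^{5/6}+o(t^{5/6}).
\]
Here $\alpha\approx1.315$ is the constant found by Calvez, Henderson, Mirrahimi and Turanova, and $\beta\approx1.54$ is given by explicit integrals of Airy functions. The delay is much larger than a correction of Bramson type. It arises because the ancestors of the individuals at the front have travelled along the edge of the region already invaded, so that the front is slowed down by its own past.\\
\\
\underline{Key Words:} structured population, nonlocal reaction-diffusion equation, accelerating fronts, cane toads equation, algebraic delay.
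\end{abstract}

\section{Introduction}

This paper is concerned with the position of the invasion front for the solution $n(t,x,\theta)$ of the nonlocal Cauchy problem
\begin{equation}
\begin{cases}
\partial_{t}n-\theta\partial_{xx}n-\partial_{\theta\theta}n=(1-\rho)n,\qquad\rho(t,x)={\displaystyle\int_{1}^{\infty}}n(t,x,\theta)d\theta, & t>0,\ x\in\R,\ \theta>1,\\
\partial_{\theta}n(t,x,1)=0, & t>0,\ x\in\R,\\
n(0,x,\theta)=n_{0}(x,\theta), & x\in\R,\ \theta>1.
\end{cases}\label{eq:main}
\end{equation}
We show that the front of the total population $\rho$ is located at $\alpha t^{3/2}-\beta t^{5/6}+o(t^{5/6})$, and we compute $\beta$.

Equation \eqref{eq:main} was proposed in \cite{BCMV} for the invasion of Australia by cane toads. The trait $\theta$ is the motility of an individual and is subject to mutations. All traits reproduce at the same rate. The competition is local in space and nonlocal in the trait. The most motile individuals reach the empty territory first and reproduce there, so that the motility at the front keeps increasing. This mechanism is known as spatial sorting.

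\subparagraph{Acceleration along an environmental gradient.}

Our starting point is the work of Peltier \cite{Pel} on the model of \cite{ACR,ABR}. That model has the same kind of competition, but the trait acts on growth rather than on motion. Extending the scalar result of Hamel and Roques \cite{HR}, Peltier proves that a well-oriented heavy tail in the initial data makes the invasion accelerate, and he encloses the level sets of the total population. Since there is no comparison principle, only small levels are reached and the state behind the front is left undetermined. For heavy tails this does not prevent one from finding the rate of invasion, which is set by the linearized equation. Problem \eqref{eq:main} is discussed in \cite{Pel} as another structured model in which acceleration occurs. There the same difficulty affects the position of the front itself, because this position depends on the state behind the front.

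\subparagraph{Spatial sorting with local competition.}

A formal analysis of the linearized equation predicts a front at $\frac{4}{3}t^{3/2}$ \cite{BCM}. This was proved in \cite{BMR,BHR} when $(1-\rho)n$ is replaced with $(1-n)n$, a case in which the comparison principle holds.

\subparagraph{The model \eqref{eq:main}.}

The order $t^{3/2}$ was obtained in a weak sense in \cite{BHR}. Calvez, Henderson, Mirrahimi and Turanova \cite{CHMT} then discovered that the linear prediction fails, since the optimal trajectories of the linearized problem cross the saturated region. They solved the variational problem in which this region is avoided, and found a constant $\alpha\approx1.315<\frac43$. For front-like initial data they proved \cite[Theorem 1.2]{CHMT} that, for each $\eps>0$, there is $\delta>0$ such that
\[
\liminf_{t\to+\infty}\frac{\min\{x\mid\rho(t,x)\leq1/2\}}{t^{3/2}}\leq\alpha,\qquad\limsup_{t\to+\infty}\frac{\max\{x\mid\rho(t,x)\geq\delta\}}{t^{3/2}}\geq\alpha-\eps.
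\]
This is the work closest to ours. As its authors explain, these bounds allow the front to oscillate, and allow different levels to move at different rates.

\subparagraph{Corrections to the leading order.}

For the Fisher-KPP equation, the front lags behind its leading order by a multiple of $\ln t$ \cite{Bra}. The same holds for \eqref{eq:main} when the traits are bounded \cite{BHRlog}. Since the diffusion length at the front of \eqref{eq:main} is of order $\sqrt{t}$, the analogous delay would be of order $\sqrt{t}\ln t$. Larger delays are known in other settings. When the diffusivity is a prescribed function that varies over a time interval of length $T$, the delay can be of order $T^{1/3}$, with a constant that involves the first zero of the Airy function \cite{FZ,NRR,MZ}. The underlying object is a Brownian motion pressed against a curved barrier, see \cite{FS}. Algebraic delays also occur for the nonlocal Fisher-KPP equation with a slowly decaying competition kernel \cite{BHRnl}.

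\subparagraph{The delay in model \eqref{eq:main}.}

We show that the Airy mechanism is at work in the autonomous equation \eqref{eq:main}, and produces a delay of order $\sqrt{t}\times t^{1/3}$. In contrast with \cite{FZ,NRR,MZ}, the barrier is not given: it is the front itself at earlier times. We therefore have to prove that the invaded region does act as a barrier, and to control the feedback of the past delay on the present one. This feedback enters the value of $\beta$.

\section{Assumptions and main results}

\subsection{The initial data}

The following assumption is in force in the whole paper. It covers compactly supported data as well as the front-like data of \cite{CHMT}.

\begin{assumption}\label{assu:n0}
The function $n_{0}$ is measurable, is not almost everywhere zero, and satisfies $0\leq n_{0}\leq C_{0}\one_{\{x\leq C_{0},\ \theta\leq C_{0}\}}$ for some $C_{0}>1$.
\end{assumption}

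A fixed point argument for the norm $\|n\|_{\infty}+\int\sup_{x}|n|d\theta$, which grows at most like $e^{t}$, provides a unique global nonnegative mild solution of \eqref{eq:main}. It is positive and classical for $t>0$. This is the solution we consider.

\subsection{The reference trajectory}\label{subsec:traj}

A \emph{path} is an absolutely continuous map $\gamma=(x,\theta)$ from an interval into $\R\times[0,+\infty)$. Its action is
\[
\A(\gamma)=\int\Big(\frac{\dot{x}^{2}}{4\theta}+\frac{\dot{\theta}^{2}}{4}\Big)ds,\qquad\text{with }0/0=0.
\]
Our constants are read off the optimal path of \cite{CHMT}, which we now describe. For $\zeta\geq-\frac12$, set
\[
\mathcal{R}=-\frac{\Ai'(\zeta)}{\Ai(\zeta)}>0,\qquad\omega=\mathcal{R}'=\mathcal{R}^{2}-\zeta=\frac{1}{\Ai(\zeta)^{2}}\int_{\zeta}^{\infty}\Ai^{2},\qquad D=\frac{\mathcal{R}}{\omega^{2}},
\]
and consider the equation
\begin{equation}
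\omega^{3}D^{3}=(1+D)^{3/2}-1-\tfrac{3}{2}D.\label{eq:match}
\end{equation}
At $\zeta=-\frac12$ one has $\mathcal{R}\approx0.4290$ and $D\approx0.917$, and the two sides of \eqref{eq:match} are about $0.25$ and $0.28$. At $\zeta=0$ one has $\mathcal{R}\approx0.7290$ and $D\approx2.58$, and they are about $2.58$ and $1.90$. Hence \eqref{eq:match} has a root $\zeta_{0}\in(-\frac12,0)$. As $\zeta$ decreases from $+\infty$ to $\zeta_{0}$, the formulas
\[
s=\int_{\zeta}^{\infty}\Ai^{2},\qquad x=\tfrac43s^{3/2},\qquad\theta=\Ai(\zeta)^{2},\qquad p=\frac{\sqrt{s}}{\theta},\qquad q=\mathcal{R}(\zeta)
\]
define a first arc, parametrized by the time $s$, along which
\begin{equation}
\dot{x}=2p\theta,\qquad\dot{\theta}=2q,\qquad\dot{q}=-p^{2}.\label{eq:ham}
\end{equation}
We continue it by a second arc, on which $p$ is constant and \eqref{eq:ham} holds, up to the time $S$ at which $q$ vanishes. The second arc lasts $D(\zeta_{0})$ times as long as the first one, and \eqref{eq:match} means that $x(S)=\frac43S^{3/2}$. Finally, we replace $(x,\theta,p,q)$ with
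\[
s\mapsto\big(\lambda^{3/2}S^{-3/2}x,\ \lambda S^{-1}\theta,\ (\lambda S)^{1/2}p,\ \lambda q\big)(Ss),\qquad s\in(0,1],
\]
which still solves \eqref{eq:ham}, and we select $\lambda>0$ so that the action equals $1$.

We denote the result by $(x_{*},\theta_{*},p,q)$, and the junction time by $s_{0}=1/(1+D(\zeta_{0}))$. We set
\[
\alpha=x_{*}(1),\qquad c_{*}=\tfrac32\alpha,\qquad\eta_{*}=\theta_{*}(1),\qquad p_{1}=p(1),\qquad F=-\dot{p}.
\]
In the variable $\sqrt{s_{0}}$, equation \eqref{eq:match} is the one of \cite[Theorem 1.3]{CHMT}, whose root is unique, and $\alpha$ is the constant called $\alpha^{*}$ there. The function $F$ is the force with which the path presses on the curve $x=\alpha s^{3/2}$. With $-a_{1}\approx-2.338$ the largest zero of $\Ai$, we define
\begin{equation}
\kappa=a_{1}\int_{0}^{s_{0}}\theta_{*}^{1/3}F^{2/3}ds,\qquad G=\int_{0}^{s_{0}}s^{5/6}F\,ds,\qquad\beta=\frac{\kappa}{p_{1}+G}.\label{eq:beta}
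\end{equation}
By Lemma \ref{lem:traj} below, these numbers are finite and positive. A rough quadrature, which the proofs do not use, gives $s_{0}\approx0.45$, $p_{1}\approx0.95$, $\kappa\approx1.97$, $G\approx0.33$ and $\beta\approx1.54$.

\subsection{Main result: the delay of the accelerating front}

\begin{thm}[Two-term position of the front]\label{thm:main}
Let $n_{0}$ satisfy Assumption \ref{assu:n0}, and set
\[
X(t)=\alpha t^{3/2}-\beta t^{5/6}.
\]
Then, for every $\eps>0$,
\begin{equation}
\lim_{t\to+\infty}\ \sup_{x\geq X(t)+\eps t^{5/6}}\rho(t,x)=0,\qquad\lim_{t\to+\infty}\ \sup_{\eps t^{3/2}\leq x\leq X(t)-\eps t^{5/6}}|\rho(t,x)-1|=0.\label{eq:result}
\end{equation}
In particular, for every level $\mu\in(0,1)$,
\[
\max\{x\in\R\mid\rho(t,x)=\mu\}=\alpha t^{3/2}-\beta t^{5/6}+o(t^{5/6})\qquad\text{as }t\to+\infty.
\]
\end{thm}

Neither constant depends on the level or on the initial data. The second term is large for a long time, since it exceeds the gap $(\frac43-\alpha)t^{3/2}$ with the linear prediction until $t$ is close to $800$. The theorem says nothing about the region $x\leq o(t^{3/2})$, and we do not prove that $\rho$ is bounded there.

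Here is the idea of the proof. The individuals at the front at time $T$ descend from lineages close to the rescaled path $(x_{*},\theta_{*})$. Up to time $s_{0}T$, these lineages have a diffusivity $T\theta_{*}$ and are pushed by a force $T^{-3/2}F$ against the invaded region, where they cannot grow. They stay at a distance of order $T^{5/6}$ from it, which costs a factor $e^{-\kappa T^{1/3}}$. If the front was delayed by $\beta t^{5/6}$ at earlier times, they recover a factor $e^{\beta GT^{1/3}}$. A delay $\beta T^{5/6}$ at the final time yields a factor $e^{\beta p_{1}T^{1/3}}$. The balance of these three factors is \eqref{eq:beta}. We turn this into two inequalities, which bound an advance of the front by its past lag, and a lag by its past advance. Both have the ratio $G/p_{1}<1$, and the theorem follows.

This argument can only start once we know that $\rho$ is close to $1$ behind $\alpha t^{3/2}$, and that the traits at the front are close to $\eta_{*}t$. These facts are not contained in the references above, so we prove them first. The main step is an entropy estimate, which shows that a lineage cannot profit from moving gaps of $\rho$ inside the invaded region.

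\subparagraph{Outline of the paper.}

Section \ref{sec:prelim} gathers the properties of the reference trajectory, a priori estimates, a compactness result and two lower bounds. Section \ref{sec:lead} describes the invaded region at the leading order. Section \ref{sec:delay} contains the two inequalities and the proof of Theorem \ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

The letters $c$ and $C$ stand for positive constants that may change from line to line. We write $H_{\tau}(x)=(4\pi\tau)^{-1/2}e^{-x^{2}/4\tau}$ for the heat kernel.

\subsection{Properties of the reference trajectory}

Set $A(s)=\int_{0}^{s}(p^{2}\theta_{*}+q^{2})$, so that $A(1)=1$.

\begin{lem}\label{lem:traj}
The following properties hold.
\begin{enumerate}
\item[(i)] $x_{*}\geq\alpha s^{3/2}$, with equality on $[0,s_{0}]$. Moreover $0\leq q\leq C\ln(e/s)$ and $\eta_{*}s\leq\theta_{*}\leq Cs\ln(e/s)$.
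\item[(ii)] $\sqrt{s}\,p$ is nondecreasing, $0<F\leq p/(2s)$ on $(0,s_{0})$, and $F=0$ on $(s_{0},1]$.
\item[(iii)] $c_{*}p_{1}=1+\eta_{*}p_{1}^{2}$, and $A-px_{*}-q\theta_{*}+sq^{2}=-\frac14px_{*}$ on $(0,s_{0}]$.
\item[(iv)] $2p_{1}\eta_{*}<c_{*}$, $\ \eta_{*}p_{1}^{2}<1$, $\ Fx_{*}\leq\frac23$ and $G<p_{1}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i) and (ii) we may argue before the final rescaling. By \eqref{eq:ham}, $\theta$ is concave, and it vanishes at $s=0$. Thus $\omega=s/\theta=\sqrt{s}\,p$ increases with $s$ on the first arc, even if this arc is extended to $\zeta=-\frac12$. This gives $F\leq p/(2s)$, and the bounds on $q$ and $\theta$ follow from \eqref{eq:ham}. It also shows that $D$ increases with $\zeta$, whence $0.9<D(\zeta_{0})<3$. At the junction, \eqref{eq:match} yields
\[
\omega q=\omega^{3}D=\frac{(1+D)^{3/2}-1-\frac32D}{D^{2}}\geq\frac{5}{18}>\frac14,
\]
because the quotient decreases with $D$. On the first arc, $\dot{p}$ has the sign of $\theta-4sq=\theta(1-4\omega q)$. This function vanishes at $s=0$ and is negative at the junction. It is convex, since its derivative $4\omega^{2}-2q$ increases. Hence $F>0$.

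On the second arc, consider $d=x-\frac43s^{3/2}$. Since $x$ is a cubic polynomial, $\ddot{d}$ is strictly concave. At the junction, $d=\dot{d}=0$ and $\ddot{d}=(4\omega q-1)/\sqrt{s}>0$. Thus $d$ is first convex, then concave. As $d(S)=0$, we get $d\geq0$ and $\dot{d}(S)<0$. This completes (i) and (ii), and proves $2p_{1}\eta_{*}<c_{*}$.

The product $\dot{p}\,(s\dot{x}_{*}-\frac32x_{*})$ vanishes on both arcs. A differentiation then shows that
\[
A=\tfrac32px_{*}+q\theta_{*}-s(p^{2}\theta_{*}+q^{2}),
\]
both sides tending to $0$ with $s$. Taking $s=1$ gives the first identity in (iii). The second one follows from $sp^{2}\theta_{*}=\frac34px_{*}$ on $(0,s_{0}]$.

From $2\eta_{*}p_{1}^{2}<c_{*}p_{1}=1+\eta_{*}p_{1}^{2}$ we deduce $\eta_{*}p_{1}^{2}<1$ and $\alpha p_{1}<\frac43$. By (ii), $F\leq\frac12p_{1}\sqrt{s_{0}}\,s^{-3/2}$. Therefore $Fx_{*}\leq\frac23$, and $G\leq\frac32s_{0}^{5/6}p_{1}<p_{1}$ since $s_{0}<1/1.9$.
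\end{proof}

Our upper bounds rely on the function
\[
\Phi(s,x,\theta)=p(s)\big(x-x_{*}(s)\big)+q(s)\big(\theta-\theta_{*}(s)\big)+A(s)-s.
\]
By \eqref{eq:ham}, it satisfies
\begin{equation}
\partial_{s}\Phi+\theta(\partial_{x}\Phi)^{2}+(\partial_{\theta}\Phi)^{2}+1=F\,(x_{*}-x),\qquad\Phi(1,x,\theta)=p_{1}(x-\alpha).\label{eq:HJ}
\end{equation}
Consequently, along any path $\gamma$ of finite action,
\begin{equation}
\frac{d}{ds}\Phi(s,\gamma(s))\leq\frac{\dot{x}^{2}}{4\theta}+\frac{\dot{\theta}^{2}}{4}-1+F\,(x_{*}-x)-\frac{(\dot{\theta}-\dot{\theta}_{*})^{2}}{4}.\label{eq:calib}
\end{equation}
If $\gamma(0)=(0,0)$, then $\theta=O(s^{1/2})$ and $x=O(s^{3/4})$, so that $\Phi(s,\gamma(s))\to0$ as $s\to0$.

\begin{lem}\label{lem:reach}
Let $\gamma$ be a path on $[0,1]$ with $x(0)\leq0$, $\theta(0)=0$ and $\A(\gamma)\leq1$. Then $x(1)\leq\frac43$, and $x(1)<1$ if $\theta(1)=0$. Moreover $\frac43\leq\alpha^{2}\leq\frac{16}{9}$.
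\end{lem}

\begin{proof}
Set $k^{2}=\int\dot{\theta}^{2}$. The Cauchy-Schwarz inequality gives $x(1)_{+}^{2}\leq(4-k^{2})\int\theta$ and $\int\theta=\int(1-s)\dot{\theta}\leq k/\sqrt{3}$. Hence $x(1)_{+}^{2}\leq\frac{16}{9}$, which applies in particular to the reference trajectory. If $\theta(1)=0$, then $\int\theta=\int(\frac12-s)\dot{\theta}\leq k/\sqrt{12}$, so that $x(1)_{+}^{2}\leq\frac89$. Finally, integrating \eqref{eq:calib} along $(\alpha s^{3/2},s)$ gives $0\leq\frac{9}{16}\alpha^{2}-\frac34$.
\end{proof}

\subsection{A priori estimates}

Let $W^{1},W^{2}$ be independent Brownian motions. The diffusion with generator $\theta\partial_{xx}+\partial_{\theta\theta}$, reflected at $\theta=1$ and started at $(x,\theta)$, is
\[
\Theta_{t}=1+|\theta-1+\sqrt{2}\,W_{t}^{1}|,\qquad\mathsf{X}_{t}=x+\sqrt{2}\,W_{\tau_{t}}^{2},\qquad\tau_{t}=\int_{0}^{t}\Theta_{s}ds.
\]
Its semigroup $\mathcal{P}_{t}$ is symmetric for the Lebesgue measure. For $0\leq s\leq t$, the Feynman-Kac formula reads
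\begin{equation}
n(t,x,\theta)=\E\Big[n(t-s,\mathsf{X}_{s},\Theta_{s})\exp\int_{0}^{s}\big(1-\rho(t-r,\mathsf{X}_{r})\big)dr\Big].\label{eq:FK}
\end{equation}

\begin{lem}[Rough bounds]\label{lem:apriori}
We have
\begin{gather}
n(t,x,\theta)\leq C_{0}e^{t-(\theta-C_{0})_{+}^{2}/4t},\qquad\int_{\theta\geq3t}\theta\sup_{x}n(t,x,\theta)\,d\theta\leq Ce^{-t},\label{eq:tail}\\
\int_{\R}\rho(t,x')e^{-|x-x'|/\sqrt{T}}dx'\leq C\sqrt{T}\qquad\text{if }T\geq\max(1,t).\label{eq:mass}
\end{gather}
For $t\geq1$, we also have $n\leq C\sqrt{t}$ and $\rho\leq Ct^{3/2}$ everywhere, and $n\leq Ce^{-t/2}$ if $\theta\geq3t$ or $x\geq6t^{3/2}$. Finally, for fixed $t_{0},N>0$, there is $C$ such that
\begin{equation}
n(t_{0},x,\theta)\leq Ce^{-\theta^{2}/C-Nx_{+}},\qquad n(t_{0},x,\theta)\geq e^{-C\theta^{2}}\quad\text{if }|x|\leq N.\label{eq:t0}
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:FK}, $n\leq C_{0}e^{t}\PP(\mathsf{X}_{t}\leq C_{0},\ \Theta_{t}\leq C_{0})$. This gives \eqref{eq:tail} and the bound for $\theta\geq3t$. If $\theta\leq3t$, then $\tau_{t}\leq6t^{2}$ outside an event of probability at most $2e^{-9t/4}$, and the bound for $x\geq6t^{3/2}$ follows.

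Let $\varphi(x')=e^{-|x-x'|/\sqrt{T}}/(2\sqrt{T})$ and $m=\int\rho\varphi$. We have $\partial_{t}\rho=\partial_{xx}\int\theta n\,d\theta+\rho(1-\rho)$, with $\int\theta n\,d\theta\leq3T\rho+C$ for $t\leq T$. Since $\varphi''\leq\varphi/T$, Jensen's inequality yields $m'\leq C+4m-m^{2}$, hence \eqref{eq:mass}.

For $\theta\leq3t$ we use $n(t,x,\theta)\leq e\,\E[H_{\tau_{1}}*n(t-1,\cdot,\Theta_{1})(x)]$. The event $\{\tau_{1}>4t\}$ contributes at most $Ce^{t-t^{2}/4}$. Outside it, $H_{\tau_{1}}(x)\leq Ce^{-|x|/\sqrt{t}}$. Since $\Theta_{1}$ has a bounded density, \eqref{eq:mass} gives $n\leq C\sqrt{t}$. The bound on $\rho$ follows from this and \eqref{eq:tail}.

The upper bound in \eqref{eq:t0} follows by taking the geometric mean of the Gaussian bound on $\PP(\Theta_{t_{0}}\leq C_{0})$ and of
\[
\PP(\mathsf{X}_{t_{0}}\leq C_{0})\leq e^{-2N(x-C_{0})}\E e^{4N^{2}\tau_{t_{0}}}\leq Ce^{-2Nx+C\theta}.
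\]
For the lower bound, note that $n(t_{0})\geq c\,\mathcal{P}_{t_{0}}n_{0}$. The kernel of $\mathcal{P}_{t_{0}}$ is at least $H_{t_{0}}(\theta-\theta')\E[H_{\tau_{t_{0}}}(x-x')\mid\Theta_{t_{0}}=\theta']$. For bounded $x,x',\theta'$, this conditional expectation is at least $c/\sqrt{\theta}$.
\end{proof}

\subsection{Local limits}

For $y\in\R$ and $\eta\geq0$, define
\[
U(y,\eta)=\liminf_{t\to+\infty,\ (y',\eta')\to(y,\eta)}-\frac1t\ln n(t,t^{3/2}y',t\eta'),\qquad Z=\{(y,\eta)\mid y\geq0,\ U(y,\eta)=0\}.
\]
The function $U$ is lower semicontinuous. By Lemma \ref{lem:apriori} it is nonnegative, and $Z$ is a compact subset of $[0,6]\times[0,3]$. For any closed set $E\subset[0,+\infty)^{2}$ disjoint from $Z$, there is $\delta>0$ such that
\begin{equation}
n(t,x,\theta)\leq e^{-\delta t}\qquad\text{if }(x/t^{3/2},\theta/t)\in E\text{ and }t\text{ is large}.\label{eq:offZ}
\end{equation}
We set
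\[
\oa=\max\big(\{\alpha\}\cup\{y\mid(y,\eta)\in Z\text{ for some }\eta\}\big),\qquad y_{0}=\max\big(\{0\}\cup\{y\mid(y,0)\in Z\}\big).
\]
To the right of $y_{0}t^{3/2}$, the individuals of low motility are negligible. There the solution looks locally like a system of species that differ only by their diffusivities.

\begin{defn}\label{def:neutral}
A \emph{neutral solution} with constants $\eta_{0}\in(0,1)$ and $M\geq1$ consists of a finite measure $\nu$ on $[\eta_{0},3]$ and a measurable family of positive functions $f_{\eta}(t,\xi)$, of polynomial growth, that are classical solutions on $\R^{2}$ of
\[
\partial_{t}f_{\eta}-\eta\partial_{\xi\xi}f_{\eta}=(1-\varrho)f_{\eta},\qquad\varrho=\int f_{\eta}\,\nu(d\eta),
\]
and satisfy $\varrho\leq M$ and $|\partial_{\xi}\varrho|\leq M$. We allow $\nu=0$.
\end{defn}

\begin{lem}[Local limits]\label{lem:local}
Let $y>y_{0}$. There are $\eta_{0},M,\delta>0$ such that, for $t$ large,
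\begin{equation}
\rho(t,x)\leq M,\qquad|\rho(t,x)-\rho(t,x')|\leq M\frac{|x-x'|}{\sqrt{t}}+e^{-\delta t},\qquad\forall x,x'\geq yt^{3/2}.\label{eq:lip}
\end{equation}
If $t_{k}\to+\infty$ and $x_{k}\geq yt_{k}^{3/2}$, a subsequence of $\rho(t_{k}+t,x_{k}+\sqrt{t_{k}}\,\xi)$ converges locally uniformly to the density $\varrho$ of a neutral solution with constants $\eta_{0},M$. If moreover $x_{k}/t_{k}^{3/2}\to y'$, then $\nu$ is carried by $\{\eta\mid(y',\eta)\in Z\}$.
\end{lem}

\begin{proof}
Fix $y_{0}<y_{1}<y_{2}<y_{3}<y$. By \eqref{eq:offZ}, for $\eta_{0}$ small enough, $n$ is exponentially small on $\{x\geq y_{1}t^{3/2},\ \theta\leq2\eta_{0}t\}$. By symmetry of the semigroup,
\[
\int\mathcal{P}_{s}h(x,\theta)d\theta=\int\E\big[H_{\tau_{s}}*h(\cdot,\theta)(x)\,\big|\,\Theta_{0}=\theta\big]d\theta.
\]
Let $Q_{s}h(x)$ be the right-hand side with the expectation restricted to the event $\{\eta_{0}ts\leq\tau_{s}\leq4ts\}$. Take $x\geq y_{2}t^{3/2}$ and $s\in(0,1]$, and let $h$ be $n$ or $(1-\rho)n$ at time $t-s$. Then $h$ is polynomially bounded in $t$, and the discarded part is exponentially small. Indeed, for $2\eta_{0}(t-s)\leq\theta\leq3(t-s)$ the discarded event has probability at most $Ce^{-ct^{2}}$. Larger traits are controlled by \eqref{eq:tail}. For smaller traits, $h$ is exponentially small to the right of $y_{1}t^{3/2}$, and a displacement of size $(y_{2}-y_{1})t^{3/2}$ has probability at most $Ce^{-ct^{2}}$. Hence, for $x\geq y_{2}t^{3/2}$ and up to exponentially small errors,
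\[
\rho(t)\leq e\,Q_{1}n(t-1),\qquad\rho(t)=Q_{1}n(t-1)+\int_{0}^{1}Q_{s}[(1-\rho)n](t-s)\,ds.
\]
The kernels retained in $Q_{s}$ satisfy $H_{\tau}+\sqrt{ts}\,|H_{\tau}'|\leq C(ts)^{-1/2}e^{-|x|/\sqrt{ts}}$. The first relation and \eqref{eq:mass} thus bound $\rho$ for $x\geq y_{2}t^{3/2}$. The second one then gives \eqref{eq:lip} for $x,x'\geq y_{3}t^{3/2}$.

The rescaled densities solve $\partial_{t}\rho_{k}=\partial_{\xi\xi}a_{k}+\rho_{k}(1-\rho_{k})$, with $a_{k}$ locally bounded uniformly in $k$. Together with \eqref{eq:lip}, this gives a subsequence that converges locally uniformly to a H\"older continuous function $\varrho$. Along a further subsequence, the measures $t_{k}n(t_{k}+t,x_{k}+\sqrt{t_{k}}\xi,t_{k}\eta)\,dt\,d\xi\,d\eta$ converge to a measure $f$. By \eqref{eq:tail} and \eqref{eq:offZ}, $f$ has the announced support in $\eta$ and its marginal is $\varrho\,dt\,d\xi$. The mutation term carries a factor $t_{k}^{-2}$, so that $\partial_{t}f-\eta\partial_{\xi\xi}f=(1-\varrho)f$ in the sense of distributions.

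We disintegrate $f=f_{\eta}\,\nu(d\eta)$, with the normalization $\iint(1+t^{2}+\xi^{2})^{-2}f_{\eta}=1$. For $\nu$-almost every $\eta$, the nonnegative measure $f_{\eta}$ solves the same linear equation. By interior estimates it is a classical solution of polynomial growth, uniformly in $\eta$. By the maximum principle it is positive.
\end{proof}

The limit $\varrho$ is either identically zero or everywhere positive. A contradiction argument therefore gives the following Harnack property. For $y>y_{0}$ and $\eps,R>0$, there is $c>0$ such that, for $t$ large and $x\geq yt^{3/2}$,
\begin{equation}
\max_{|x'-x|\leq R\sqrt{t}}\rho(t,x')\geq\eps\quad\Longrightarrow\quad\min_{|x'-x|\leq R\sqrt{t}}\rho(t,x')\geq c.\label{eq:harnack}
\end{equation}

\subsection{Two lower bounds}

For $\lambda\geq1$ and $0<t\leq T$, we set
\begin{equation}
x_{T}(t)=(\lambda T)^{3/2}x_{*}(\tfrac tT),\quad\theta_{T}(t)=\lambda T\theta_{*}(\tfrac tT),\quad p_{T}(t)=\sqrt{\lambda/T}\,p(\tfrac tT),\quad F_{T}=-\dot{p}_{T}.\label{eq:scaled}
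\end{equation}
The path $(x_{T},\theta_{T})$ has action $\lambda^{2}T$. It satisfies $\dot{x}_{T}=2p_{T}\theta_{T}\leq C\sqrt{t}$, $\theta_{T}\geq\eta_{*}t$ and $p_{T}\leq C/\sqrt{t}$.

The first lemma carries mass along this path, to the right of a barrier. We differentiate an average of $\ln n$, as in Nash's lower bound for the heat kernel \cite{Nash}.

\begin{lem}[Mass carried along a barrier]\label{lem:carry}
Fix $\lambda\geq1$, $\eps>0$ and $t_{0}>\max(1,4/\eta_{*}^{2})$. There is $C_{1}>0$ with the following property. For a sequence $T\to+\infty$, let $h=h_{T}$ be Lipschitz functions on $[t_{0},T]$, with $h(t_{0})$ bounded, such that
\[
\rho(t,x)\leq1/t\qquad\text{for }t_{0}\leq t\leq T\text{ and }x\geq x_{T}(t)+h(t).
\]
Let $m_{T}$ be the mass of $n(T)$ in $\{|x-x_{T}(T)-h(T)|\leq C_{1}\sqrt{T},\ |\theta-\lambda\eta_{*}T|\leq\sqrt{T}\}$. Then, for $T$ large,
\[
\ln m_{T}\geq(1-\lambda^{2})T-(\lambda\kappa+\eps)T^{1/3}-\int_{t_{0}}^{T}\Big(p_{T}\dot{h}+C_{1}\frac{\dot{h}^{2}}{t}\Big)dt.
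\]
\end{lem}

\begin{proof}
Let $\phi\in C_{c}^{\infty}(0,+\infty)$ and $\psi\in C_{c}^{\infty}(-1,1)$ be nonnegative with unit $L^{2}$ norm, $\psi$ being even. Let $\mathsf{z},\mathsf{u}$ be independent random variables with densities $\phi^{2},\psi^{2}$, and set $\bar{z}=\E\mathsf{z}$. Given a positive function $\Lambda\in C^{1}([0,1])$, define
\[
\ell(t)=t^{5/6}\Big(\frac{T+1-t}{T}\Big)^{1/3}\Lambda(\tfrac tT),\qquad\mathsf{x}=x_{T}+h+\ell\mathsf{z},\qquad\vartheta=\theta_{T}+\sqrt{t}\,\mathsf{u}.
\]
Note that $\vartheta\geq\theta_{T}/2>1$ and $\rho(t,\mathsf{x})\leq1/t$. Set $w=\ln n$ and $\mathcal{G}(t)=\E\,w(t,\mathsf{x}(t),\vartheta(t))$. We use the equation
\[
w_{t}=\theta(w_{xx}+w_{x}^{2})+w_{\theta\theta}+w_{\theta}^{2}+1-\rho,
\]
integrate the second derivatives by parts in $\mathsf{z}$ and $\mathsf{u}$, and minimize with respect to $w_{x}$ and $w_{\theta}$. This gives
\begin{align*}
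\mathcal{G}' & \geq1-\frac1t-\E\Big[\frac{1}{4\vartheta}\Big(\dot{\mathsf{x}}-\frac{2\vartheta\phi'(\mathsf{z})}{\ell\phi(\mathsf{z})}\Big)^{2}+\frac14\Big(\dot{\vartheta}-\frac{2\psi'(\mathsf{u})}{\sqrt{t}\,\psi(\mathsf{u})}\Big)^{2}\Big]\\
& \geq1-\E\Big[\frac{\dot{\mathsf{x}}^{2}}{4\vartheta}+\frac{\dot{\vartheta}^{2}}{4}\Big]-\frac{\theta_{T}\|\phi'\|_{2}^{2}}{\ell^{2}}-\frac{\dot{\ell}}{2\ell}-\frac Ct.
\end{align*}
Since $\mathsf{u}$ is centered, $\E\dot{\vartheta}^{2}\leq\dot{\theta}_{T}^{2}+C/t$ and $\E\vartheta^{-1}\leq\theta_{T}^{-1}(1+C/t)$. Hence
\[
\E\Big[\frac{\dot{\mathsf{x}}^{2}}{4\vartheta}+\frac{\dot{\vartheta}^{2}}{4}\Big]\leq\frac{\dot{x}_{T}^{2}}{4\theta_{T}}+\frac{\dot{\theta}_{T}^{2}}{4}+p_{T}(\dot{h}+\bar{z}\dot{\ell})+C\,\frac{1+\dot{h}^{2}+\dot{\ell}^{2}}{t}.
\]
We now integrate over $[t_{0},T]$. The term $\dot{\ell}^{2}/t\leq Ct^{-4/3}+C(T+1-t)^{-4/3}$ has a bounded integral. Since $\ell(T)=\Lambda(1)\sqrt{T}$, we have $\int p_{T}\dot{\ell}\leq C+\int F_{T}\ell$. At time $t_{0}$, $\mathsf{x}$ is bounded and $\vartheta\leq C\ln T$, so that $\mathcal{G}(t_{0})\geq-C\ln^{2}T$ by \eqref{eq:t0}. At time $T$, Jensen's inequality gives $\mathcal{G}(T)\leq\ln(Cm_{T}/T)$, provided $C_{1}$ is large. With $L(s)=s^{5/6}(1-s)^{1/3}\Lambda(s)$, we obtain
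\[
\ln m_{T}\geq(1-\lambda^{2})T-\int_{t_{0}}^{T}\Big(p_{T}\dot{h}+C_{1}\frac{\dot{h}^{2}}{t}\Big)dt-\lambda T^{1/3}\int_{0}^{1}\Big(\frac{\theta_{*}\|\phi'\|_{2}^{2}}{L^{2}}+\bar{z}FL\Big)ds-o(T^{1/3}).
\]

It remains to choose $\phi$ and $\Lambda$. The infimum of $\|\phi'\|_{2}^{2}+\bar{z}$ is the first Dirichlet eigenvalue of $-\partial_{zz}+z$ on $(0,+\infty)$, which is $a_{1}$. Let $\Lambda_{0}$ correspond to $L=(\theta_{*}/F)^{1/3}$ on $(0,s_{0})$ and $L=+\infty$ on $(s_{0},1)$. For this choice, the last integral equals $(\|\phi'\|_{2}^{2}+\bar{z})\kappa/a_{1}$. As a function of $\Lambda$, the integrand has the form $k_{1}(s)\Lambda^{-2}+k_{2}(s)\Lambda$ with $k_{1},k_{2}\in L^{1}(0,1)$. We may thus truncate $\Lambda_{0}$ from above and below, and then smooth it, while changing the integral as little as we wish.
\end{proof}

The second lemma says that, in a window moving at constant speed, the population grows until it saturates.

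\begin{lem}[Saturation in a moving window]\label{lem:window}
Fix $y>y_{0}$, $K>1$, $C_{1}>0$, $P\geq0$, $0<\eta_{-}<\eta_{+}$, a compact interval $J\subset(\eta_{-},\eta_{+})$, and
\[
0<r<r_{0}\coloneqq1-\eta_{-}P^{2}-2P^{2}(\eta_{+}-\eta_{-})^{2}/\eta_{-}.
\]
There is $c>0$ with the following property. For a sequence $T\to+\infty$, consider segments
\[
\Sigma=\big\{\big(t,\,x_{1}+2P\eta_{-}\sqrt{T}(t-T)\big)\mid T\leq t\leq T'\big\}\subset\{x\geq yt^{3/2}\},\qquad T'\leq KT.
\]
Assume that $\int_{\theta/T\notin J}n\,d\theta\to0$ uniformly within spatial distance $T$ of $\Sigma$. Assume also that the mass of $n(T)$ in $\{|x-x_{1}|\leq C_{1}\sqrt{T},\ \theta/T\in J\}$ is at least $Te^{-r(T'-T)}$. Then, for $T$ large, $\rho\geq c$ at the final point of $\Sigma$.
\end{lem}

\begin{proof}
Set $\xi=(x-x_{1})/\sqrt{T}-2P\eta_{-}(t-T)$ and $\eta=\theta/T$. For $R\geq2C_{1}$, define
\[
\varphi=e^{P\xi}\chi(\xi)^{2}\sin\frac{\pi(\eta-\eta_{-})}{\eta_{+}-\eta_{-}},\qquad\chi(\xi)=\cos\frac{\pi\xi}{2R},
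\]
for $|\xi|\leq R$ and $\eta_{-}\leq\eta\leq\eta_{+}$, and $\varphi=0$ elsewhere. With $b=2P(\eta-\eta_{-})$, we have
\[
\eta(\chi^{2})''+b(\chi^{2})'\geq-\Big(\frac{\pi^{2}\eta}{2R^{2}}+\frac{b^{2}}{2\eta}\Big)\chi^{2}.
\]
Set $\eps=(r_{0}-r)/2$. For $R$ and $T$ large, it follows that $\varphi_{t}+\theta\varphi_{xx}+\varphi_{\theta\theta}+\varphi\geq(r+\eps)\varphi$ in the sense of distributions. Thus $m(t)=T^{-1/2}\iint n\varphi$ satisfies
\[
m'\geq\Big(r+\eps-\max_{|\xi|\leq R}\rho\Big)m,\qquad m(T)\geq e^{-r(T'-T)}.
\]
By \eqref{eq:harnack} and the assumption on $J$, there is $c_{1}\in(0,1)$ such that $m\geq c_{1}$ whenever $\max_{|\xi|\leq R}\rho\geq\eps$. Hence $m'\geq rm$ whenever $m<c_{1}$, and so $m(T')\geq c_{1}$. This bounds $\max_{|\xi|\leq R}\rho(T')$ from below, and \eqref{eq:harnack} concludes the proof.
\end{proof}

\section{The invaded region at the leading order}\label{sec:lead}

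The goal of this section is the following result.

\begin{prop}\label{prop:lead}
If $(y,\eta)\in Z$ and $y>0$, then $y\leq\alpha$ and $\eta=\eta_{*}(y/\alpha)^{2/3}$. Moreover, for every $\eps>0$, $\rho(t,x)\to1$ as $t\to+\infty$, uniformly for $\eps\leq x/t^{3/2}\leq\alpha-\eps$.
\end{prop}

\subsection{An entropy estimate for neutral solutions}

We need to know that $1-\varrho$ is small on average along any curve of bounded speed. Smallness on average in space and time would not be enough, since a lineage could follow a narrow moving gap. Logarithmic entropies have been used for competition systems without comparison principle, see for instance \cite{GG,SX}. Here the entropy is taken relative to a freely diffusing population, rather than to an equilibrium.

\begin{prop}[No moving gaps]\label{prop:neutral}
Given $\eta_{0}$ and $M$, there is a function $\epsilon(L)$, tending to $0$ as $L\to+\infty$, such that every neutral solution with these constants and with $\varrho\geq1/M$ satisfies
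\[
\int_{-L}^{0}\sup_{|\xi|\leq L}|1-\varrho(t,\xi)|\,dt\leq\epsilon(L)L.
\]
\end{prop}

\begin{proof}
All estimates below are uniform over such solutions. Set $V=1-\varrho$, $a=\int\eta f_{\eta}d\nu$, $I=[-L,L]$ and $2I=[-2L,2L]$. Since $V$ is bounded and Lipschitz in $\xi$, we have $\sup_{I}|V|^{3}\leq C\int_{I}V^{2}$. It is thus enough to prove that
\begin{equation}
\int_{-L}^{0}\int_{I}V^{2}=o(L).\label{eq:goal}
\end{equation}
The equation for $\varrho$ reads $V=V^{2}-V_{t}-a_{\xi\xi}$. For a smooth function $\sigma$ with Gaussian decay, it gives
\begin{equation}
\int_{t'}^{t''}\!\!\int V\sigma=\int_{t'}^{t''}\!\!\int\big(V^{2}\sigma+V\sigma_{t}-a\sigma_{\xi\xi}\big)-\Big[\int V\sigma\Big]_{t'}^{t''}.\label{eq:test}
\end{equation}
Given a starting time $t_{0}$, we write $\tau=t-t_{0}$ and introduce the free population
\[
g_{\eta}=H_{\eta\tau}*(\one_{I}f_{\eta}(t_{0})),\qquad\sigma=\int g_{\eta}d\nu,\qquad b=\int\eta g_{\eta}d\nu.
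\]
It satisfies $\sigma_{t}=b_{\xi\xi}$ and
\begin{equation}
\sigma\geq c\,H_{\eta_{0}\tau}*\one_{I},\qquad|\partial_{\xi}^{j}\sigma|+|\partial_{\xi}^{j}b|\leq C\tau^{-j/2}H_{4\tau}*\one_{I}\quad(j=0,1,2).\label{eq:free}
\end{equation}
Set $z_{\eta}=\ln(f_{\eta}/g_{\eta})$. A direct computation gives
\[
(\partial_{t}-\eta\partial_{\xi\xi})(g_{\eta}z_{\eta})=\eta g_{\eta}(\partial_{\xi}z_{\eta})^{2}+Vg_{\eta}.
\]
By comparison with the heat equation, $z_{\eta}\geq-M\tau$, and $|\ln f_{\eta}|$ grows at most quadratically in $\xi$. Thus $g_{\eta}z_{\eta}$ has Gaussian decay and tends to $0$ in $L^{1}$ as $t\to t_{0}$. We integrate in $t,\xi,\eta$ and apply Jensen's inequality in $\eta$. With $\mathcal{J}=\int\eta g_{\eta}(\partial_{\xi}z_{\eta})^{2}d\nu$, we get
\begin{equation}
\int_{t_{0}}^{t}\!\int(\mathcal{J}+V\sigma)\leq\int\sigma(t)\ln\frac{\varrho(t)}{\sigma(t)}\,d\xi.\label{eq:entropy}
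\end{equation}

\paragraph{A sublogarithmic bound.}
We first take $t_{0}=-2L^{2}$, and claim that
\begin{equation}
\int_{t_{0}+1}^{L}\big(\|\sigma_{\xi\xi}\|_{L^{1}}+\|b_{\xi\xi}\|_{L^{1}}\big)dt\leq CL(\ln L)^{3/4}.\label{eq:sublog}
\end{equation}
Split $[\eta_{0},3]$ into $N$ equal intervals. In the kernels $H_{\eta\tau}$ and $\eta H_{\eta\tau}$, replace $\eta$ with the midpoint $\eta_{j}$ of its interval. This changes the integrand by at most $CL/(N\tau)$, hence the integral by at most $CL\ln L/N$. We are left with $N$ functions $H_{\eta_{j}\tau}''*k_{j}$, where $0\leq k_{j}\leq M\one_{I}$. By Plancherel's theorem, $\int_{0}^{\infty}\tau\|H_{\eta_{j}\tau}''*k_{j}\|_{2}^{2}d\tau\leq CL$. By the Cauchy-Schwarz inequality, each of these functions therefore contributes at most $CL\sqrt{\ln L}$ on $2I$. Outside $2I$ it contributes at most $CL$, by Gaussian decay. The choice $N\sim(\ln L)^{1/4}$ proves \eqref{eq:sublog}.

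For $t=L$, the right-hand side of \eqref{eq:entropy} is at most $C\int\sqrt{\sigma}\leq CL$. The time interval $[t_{0},t_{0}+1]$ contributes $O(L)$ to $\iint V\sigma$. Using \eqref{eq:test} on $[t_{0}+1,L]$ and \eqref{eq:sublog}, we obtain
\[
\int_{-L^{2}}^{L}\int_{2I}(\mathcal{J}+V^{2}\sigma)\leq CL(\ln L)^{3/4}.
\]
On this rectangle, $\sigma\geq c$, $|\partial_{\xi}\ln g_{\eta}|\leq C/L$ and $g_{\eta}\geq c\,m_{\eta}$, where $m_{\eta}=L^{-1}\int_{I}f_{\eta}(t_{0})$. Since $\int m_{\eta}d\nu\geq2/M$, there is a value of $\eta$, which we now fix, for which $w=\ln f_{\eta}$ satisfies
\begin{equation}
\int_{-L^{2}}^{L}E(t)dt\leq CL(\ln L)^{3/4},\qquad E(t)\coloneqq\int_{2I}(w_{\xi}^{2}+V^{2})d\xi.\label{eq:E}
\end{equation}

\paragraph{A quiet time interval.}
Fix $K\geq4$. From now on the terms $o(\cdot)$ may depend on $K$, but the constants $C$ do not. The intervals $[-2Ks,-s]$, for $s=L(2K)^{j}\leq L^{3/2}$ and $j\geq0$, do not overlap, and their number is of order $\ln L$. By \eqref{eq:E}, one of them satisfies $\int_{-2Ks}^{-s}E=o(L)$. By averaging, we can then select $t_{0}\in[-2Ks,-Ks]$, $t_{1}\in[-2s,-s]$ and $t_{2}\in[0,L]$ such that
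\begin{equation}
sE(t_{0})+sE(t_{1})+E(t_{2})+\int_{t_{0}}^{t_{1}}E=o(L),\qquad\int_{t_{0}}^{t_{1}}\sqrt{\frac{E(t)}{t-t_{0}}}\,dt=o(\sqrt{L}).\label{eq:quiet}
\end{equation}
For the last property, note that the mean value of the integral over $t_{0}\in[-2Ks,-Ks]$ is at most $C(\int_{-2Ks}^{-s}E)^{1/2}$.

We restart the free population at this new time $t_{0}$. Since $\tau\leq3KL^{3/2}$, all the heat flows below are smaller than any power of $1/L$ outside $I'=[-L-L^{9/10},L+L^{9/10}]$. By \eqref{eq:quiet}, both $\int_{I'}\varrho(t_{2})$ and $\int\sigma(t_{2})=\int_{I}\varrho(t_{0})$ are equal to $2L+o(L)$. Using $\sigma\ln(\varrho/\sigma)\leq\varrho-\sigma$ on $I'$, we deduce from \eqref{eq:entropy} that
\[
\int_{t_{0}}^{t_{2}}\!\!\int V\sigma\leq o(L).
\]
On $[t_{1},t_{2}]$, which has length at most $3s$, we have $\tau\geq Ks/2$. Hence \eqref{eq:test}, \eqref{eq:free} and \eqref{eq:quiet} give
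\[
\int_{t_{1}}^{t_{2}}\!\!\int V\sigma\geq c\int_{-L}^{0}\int_{I}V^{2}-\frac{CL}{K}-o(L).
\]
Since $K$ is arbitrary, \eqref{eq:goal} will follow from
\begin{equation}
\int_{t_{0}}^{t_{1}}\!\!\int V\sigma\geq-o(L).\label{eq:first}
\end{equation}

\paragraph{Proof of \eqref{eq:first}.}
Write $\sigma=\sigma_{1}-\sigma_{2}+\Psi_{\xi}$, where
\[
\sigma_{1}=H_{\tau}*\one_{I},\qquad\sigma_{2}=H_{\tau}*(\one_{I}V(t_{0})),\qquad\Psi=\int_{t_{0}}^{t}\partial_{\xi}(b-\sigma_{1}+\sigma_{2}).
\]
The double integrals below are over $[t_{0},t_{1}]\times\R$. Since $\|\partial_{\xi\xi}\sigma_{1}\|_{L^{1}}\leq C/\sqrt{\tau}$, identity \eqref{eq:test} gives $\iint V\sigma_{1}\geq-o(L)$. Next, $\|\sigma_{2}\|_{2}^{2}\leq E(t_{0})$, so that $\iint V\sigma_{2}=o(L)$ by \eqref{eq:quiet} and the Cauchy-Schwarz inequality. Finally, \eqref{eq:free} yields
\[
|\Psi|\leq C\sqrt{\tau},\qquad|\Psi_{\xi}|\leq C,\qquad|\Psi_{t}|+|\Psi_{\xi\xi}|\leq C/\sqrt{\tau}.
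\]
We multiply $\Psi$ by a smooth cut-off in $\xi$, equal to $1$ on $I'$ and supported in $2I$. This preserves the bounds and changes $\iint V\Psi_{\xi}$ by $o(1)$. Since $V=w_{t}-\eta w_{\xi\xi}-\eta w_{\xi}^{2}$, integrations by parts give
\[
\iint V\Psi_{\xi}=-\int w_{\xi}(t_{1})\Psi(t_{1})+\iint\Big(w_{\xi}(\Psi_{t}+\eta\Psi_{\xi\xi})-\eta w_{\xi}^{2}\Psi_{\xi}\Big).
\]
Each term is $o(L)$, by \eqref{eq:quiet} and $\int_{2I}|w_{\xi}|\leq2\sqrt{LE}$. This proves \eqref{eq:first}.
\end{proof}

\subsection{Lineages do not grow in the invaded region}

We now insert Proposition \ref{prop:neutral} into Freidlin's large deviation approach to fronts \cite{Fre}. For $s>0$, set $u(s,x,\theta)=sU(x/s^{3/2},\theta/s)$. Let $u(0,\cdot)$ be $0$ on $(-\infty,0]\times\{0\}$ and $+\infty$ elsewhere.

\begin{lem}\label{lem:path}
Let $a\geq y_{0}$ be such that
\begin{equation}
\liminf_{t\to+\infty}\ \min_{y\leq x/t^{3/2}\leq y'}\rho(t,x)>0\qquad\text{whenever }y_{0}<y<y'<a,\label{eq:sat}
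\end{equation}
and set $\Omega=\{(s,x)\mid s>0,\ y_{0}s^{3/2}<x<as^{3/2}\}$. Then, for every $z\in Z$ and $s_{1}\in[0,1)$, there is a path $\gamma$ on $[s_{1},1]$ with $\gamma(1)=z$ and
\begin{equation}
u(s_{1},\gamma(s_{1}))+\A(\gamma)+\big|\{s\mid(s,x(s))\in\Omega\}\big|\leq1-s_{1}.\label{eq:path}
\end{equation}
\end{lem}

\begin{proof}
There are $T\to+\infty$ and $(y_{T},\eta_{T})\to z$ such that $n(T,T^{3/2}y_{T},T\eta_{T})=e^{o(T)}$. We start the diffusion at this point and set
\[
\gamma^{T}(s)=\big(T^{-3/2}\mathsf{X}_{T(1-s)},\,T^{-1}\Theta_{T(1-s)}\big),\qquad s_{1}\leq s\leq1.
\]
By Brownian scaling, $\gamma^{T}$ is a continuous function of $(y_{T},\eta_{T},1/T)$ and of two Brownian motions of variance $1/T$. By Schilder's theorem and the contraction principle \cite{DZ}, it satisfies a large deviation principle with speed $T$ and good rate function $\A$, restricted to paths that end at $z$.

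Let $\Omega'$ be open with compact closure in $\Omega$, and let $\delta>0$. Denote by $I_{T}$ the part of the integral in \eqref{eq:FK} that corresponds to the times at which the rescaled path is in $\Omega'$. We claim that
\begin{equation}
\frac1T\ln\PP(I_{T}\geq\delta T)\to-\infty.\label{eq:superexp}
\end{equation}
By \eqref{eq:sat} and Lemma \ref{lem:local}, Proposition \ref{prop:neutral} applies, with common constants, to all local limits taken in the rescaled set $\Omega'$. Hence, for each fixed $L$ and for $T$ large,
\[
\int_{t-L}^{t+L}\sup_{|x'-x|\leq L\sqrt{t}}|1-\rho(t',x')|\,dt'\leq2\epsilon(L)L+1\qquad\text{if }(t/T,x/T^{3/2})\in\Omega'.
\]
Fix $R>4$ and cut time into blocks of length $\ell\geq1$. Call a block \emph{fast} if the oscillation of $\mathsf{X}$ on it exceeds $R^{2}\ell\sqrt{T}$. Since $t/T$ is bounded below in $\Omega'$, we may apply the last estimate with $L$ equal to a fixed multiple of $R^{2}\ell$. For $\ell$ large, the blocks that are not fast then contribute at most $\delta T/2$ to $I_{T}$. As $1-\rho\leq1$, the event in \eqref{eq:superexp} requires at least $\delta T/(2\ell)$ fast blocks. Conditionally on a trajectory of $\Theta$ that stays below $RT$, the blocks are fast independently, each with probability at most $2e^{-R^{3}\ell/16}$. Therefore
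\[
\PP(I_{T}\geq\delta T)\leq2e^{-(R-4)^{2}T/4}+4^{T+1}e^{-\delta R^{3}T/32},
\]
and \eqref{eq:superexp} follows since $R$ is arbitrary.

The integrand in \eqref{eq:FK} is at most $C_{0}e^{T}$, so the event in \eqref{eq:superexp} can be discarded. We get $e^{o(T)}\leq\E\,e^{T\Psi_{T}(\gamma^{T})}$, where
\[
\Psi_{T}(\gamma)=\frac1T\ln n\big(Ts_{1},T^{3/2}x(s_{1}),T\theta(s_{1})\big)+\big|\{s\mid(s,x(s))\notin\Omega'\}\big|+\delta.
\]
Define $\Psi$ in the same way, with $-u(s_{1},\gamma(s_{1}))$ as the first term. The functionals $\Psi_{T}$ are uniformly bounded above, and $\limsup\Psi_{T}(\gamma_{T})\leq\Psi(\gamma)$ whenever $\gamma_{T}\to\gamma$. The covering argument of Varadhan's upper bound \cite[Lemma 4.3.6]{DZ} then gives $0\leq\sup(\Psi-\A)$. Thus some path satisfies \eqref{eq:path} with $\Omega'$ in place of $\Omega$, up to an error $2\delta$. We conclude by letting $\delta\to0$ and $\Omega'\nearrow\Omega$. Indeed, the sublevel sets of $\A$ are compact and the three terms in \eqref{eq:path} are lower semicontinuous.
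\end{proof}

\subsection{Proof of Proposition \ref{prop:lead}}

Set $\ua=\alpha^{2}/\oa$. Lemma \ref{lem:path} with $a=y_{0}$ and $s_{1}=0$, together with Lemma \ref{lem:reach}, gives $\oa\leq\frac43$ and $y_{0}<1\leq\ua$.

\paragraph{Property \eqref{eq:sat} holds with $a=\ua$.}
Let $y_{0}<y<y'<\ua$. Choose $a'>\oa$ with $y'<\alpha^{2}/a'$, and set $\lambda=(a'/\alpha)^{2/3}$. Given $(t,x)$ with $y\leq x/t^{3/2}\leq y'$, define $T$ by $x=a'T^{3/2}$. Then
\[
\lambda^{2}<(a'/y')^{2/3}\leq t/T\leq(a'/y)^{2/3}.
\]
Since $x_{T}(t')\geq a't'^{3/2}$ and $a'>\oa$, Lemma \ref{lem:carry} applies with $h=0$ and $t_{0}$ large. It provides a mass $\exp(-(\lambda^{2}-1)T-o(T))$ near $x$ at time $T$. We then apply Lemma \ref{lem:window} with $P=0$, $x_{1}=x$, $T'=t$ and $r$ close to $1$. The assumption on $J$ holds for a large compact interval of $(0,+\infty)$, by \eqref{eq:tail} and \eqref{eq:offZ}. We obtain $\rho(t,x)\geq c$. From now on we use Lemma \ref{lem:path} with $a=\ua$.

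\paragraph{We have $y_{0}=0$.}
Suppose that $y_{0}>0$. Apply Lemma \ref{lem:path} to $z=(y_{0},0)$, with $s_{1}$ close to $1$. Let $1-\tau$ be the first time at which $(s,x(s))\notin\Omega$. Then \eqref{eq:path} gives $u(s_{1},\gamma(s_{1}))+\A(\gamma)\leq\tau$. By the Cauchy-Schwarz inequality, $\theta\leq2\tau$ on $[1-\tau,1]$, and then $|x(1-\tau)-y_{0}|\leq\sqrt{8}\,\tau^{3/2}$. Since $y_{0}(1-\tau)^{3/2}\leq y_{0}-y_{0}\tau$ and $\tau$ is small, the path is in $\Omega$ at time $1-\tau$ unless $\tau=0$. Hence $\tau=0$, the path is constant, and $(y_{0}/s_{1}^{3/2},0)\in Z$. This contradicts the definition of $y_{0}$.

\paragraph{The front.}
Let $(y,\eta)\in Z$, and let $\gamma$ be given by Lemma \ref{lem:path} on $[0,1]$. Let $s_{2}$ be the last time in $[0,s_{0}]$ at which $x(s)\leq0$. If $s_{2}>0$, then $q(s_{2})\theta(s_{2})\leq s_{2}q(s_{2})^{2}+\frac14\int_{0}^{s_{2}}\dot{\theta}^{2}$, and Lemma \ref{lem:traj} (iii) gives
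\[
\Phi(s_{2},\gamma(s_{2}))\leq\A(\gamma|_{[0,s_{2}]})-s_{2}-\tfrac14(px_{*})(s_{2}).
\]
If $s_{2}=0$, then $\gamma(0)=(0,0)$, and we read both sides as their limit $0$. For $s>s_{2}$, the term $F(x_{*}-x)$ is at most $\frac23$ when the path is in $\Omega$, and at most $(\alpha-\ua)Fs^{3/2}$ otherwise. We integrate \eqref{eq:calib} over $[s_{2},1]$ and use \eqref{eq:path} and $\int Fs^{3/2}\leq G$. This yields
\[
p_{1}(y-\alpha)+\tfrac14(px_{*})(s_{2})+\tfrac14\int_{s_{2}}^{1}(\dot{\theta}-\dot{\theta}_{*})^{2}\leq G(\alpha-\ua)\leq G(\oa-\alpha).
\]
If $\oa>\alpha$, we may take $y=\oa$, which contradicts $G<p_{1}$. Thus $\oa=\ua=\alpha$. If $y=\alpha$, the same inequality forces $s_{2}=0$ and $\theta=\theta_{*}$, so that $\eta=\eta_{*}$.

\paragraph{Behind the front.}
Let $(y,\eta)\in Z$ with $0<y<\alpha$. For $s_{1}$ close to $1$, the path of Lemma \ref{lem:path} stays in $\Omega$, because its action is at most $1-s_{1}$. By \eqref{eq:path} it is constant, and $(y/s_{1}^{3/2},\eta/s_{1})\in Z$. Since $Z$ is closed, we can continue until the first coordinate reaches $\alpha$. The previous step then gives $\eta(\alpha/y)^{2/3}=\eta_{*}$.

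Consequently, if $x_{k}/t_{k}^{3/2}$ converges in $(0,\alpha]$, the measure $\nu$ of Lemma \ref{lem:local} is carried by a single point $\eta$. The local limit then solves the Fisher-KPP equation $\varrho_{t}=\eta\varrho_{\xi\xi}+\varrho(1-\varrho)$ on $\R^{2}$. By comparison with the logistic equation,
\begin{equation}
\text{such a local limit is identically }1\text{ as soon as }\inf\varrho>0.\label{eq:liouville}
\end{equation}
Together with \eqref{eq:sat} for $a=\alpha$, this completes the proof.\qed

\section{The delay}\label{sec:delay}

For large $t$, we define
\[
\oX(t)=\max\{x\mid\rho(t,x)\geq1/t\},\qquad\uX(t)=\min\{x\geq\tfrac15\alpha t^{3/2}\mid\rho(t,x)\leq\tfrac34\}.
\]
By Proposition \ref{prop:lead}, both are equivalent to $\alpha t^{3/2}$. We measure the advance and the lag of the front by
\[
e^{+}(t)=\frac{\oX(t)-X(t)}{t^{5/6}},\qquad e^{-}(t)=\frac{X(t)-\uX(t)}{t^{5/6}},
\]
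so that $e^{\pm}(t)=o(t^{2/3})$. In this section we use \eqref{eq:scaled} with $\lambda=1$. The time $t_{0}$ is as in Lemma \ref{lem:carry}, and large enough that $\oX$ and $\uX$ lie between $\frac45\alpha t^{3/2}$ and $\frac65\alpha t^{3/2}$ for $t\geq t_{0}$.

Let $t_{k}\to+\infty$ and $0\leq B_{k}=o(t_{k}^{2/3})$. Subsections \ref{subsec:upper} and \ref{subsec:lower} prove the two implications
\begin{align}
e^{-}\leq B_{k}\text{ on }[t_{0},t_{k}]\quad & \Longrightarrow\quad e^{+}(t_{k})\leq\frac{G}{p_{1}}B_{k}+o(1),\label{eq:upper}\\
e^{+}\leq B_{k}\text{ on }[t_{0},t_{k}]\quad & \Longrightarrow\quad e^{-}(t_{k})\leq\frac{G}{p_{1}}B_{k}+o(1+B_{k}).\label{eq:lower}
\end{align}

\subsection{The upper bound \eqref{eq:upper}}\label{subsec:upper}

We use an $L^{2}$ estimate with an exponential weight, in the manner of Davies \cite{Dav}. It requires no regularity of the curve $\uX$.

\begin{proof}[Proof of \eqref{eq:upper}]
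Write $T=t_{k}$, $B=B_{k}$ and $q_{T}=q(t/T)$. For a small $\mu\geq0$, set
\[
v_{\mu}=n\,\exp\Big(T\Phi\big(\tfrac tT,\tfrac{x}{T^{3/2}},\tfrac{\theta}{T}\big)-\mu(\theta-\theta_{T})-\mu^{2}t\Big).
\]
We denote by $\|\cdot\|$ the $L^{2}$ norm in $(x,\theta)$. Since $p_{1}/\sqrt{T}\leq p_{T}\leq C$ and $q_{T}\leq C\ln T$ on $[t_{0},T]$, estimate \eqref{eq:t0} shows that $\|v_{\mu}\|$ is finite, and that $\|v_{\mu}(t_{0})\|\leq e^{C\ln^{2}T}$. As $\dot{\theta}_{T}=2q_{T}$, the terms in $\mu$ do not alter the equation \eqref{eq:HJ} satisfied by the exponent. An integration by parts, in which the Neumann condition cancels the boundary term, gives
\begin{equation}
\frac12\frac{d}{dt}\|v_{\mu}\|^{2}=-\iint\Big[\theta(\partial_{x}v_{\mu})^{2}+(\partial_{\theta}v_{\mu})^{2}+\big(F_{T}(x-x_{T})+\rho\big)v_{\mu}^{2}\Big].\label{eq:davies}
\end{equation}
In particular, $\|v_{\mu}\|$ is nonincreasing on $[s_{0}T,T]$, where $F_{T}=0$.

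Let $t_{0}\leq t<s_{0}T$, so that $x_{T}=\alpha t^{3/2}$. Define
\[
\mathcal{V}(t,x)=F_{T}\,(x-\uX)\quad\text{if }x\geq\uX,\qquad\mathcal{V}(t,x)=\tfrac{1}{12}\quad\text{if }x<\uX.
\]
On $[x_{T}/5,\uX]$ we have $\rho\geq\frac34$ and $F_{T}(\uX-x)\leq F_{T}x_{T}\leq\frac23$. Moreover $x_{T}-\uX\leq(\beta+B)t^{5/6}$ by assumption. Hence \eqref{eq:davies} yields
\begin{equation}
\frac12\frac{d}{dt}\|v_{\mu}\|^{2}\leq(\beta+B)t^{5/6}F_{T}\|v_{\mu}\|^{2}-\iint\big[\theta(\partial_{x}v_{\mu})^{2}+\mathcal{V}v_{\mu}^{2}\big]+S_{\mu},\label{eq:gron}
\end{equation}
where $S_{\mu}=\iint_{x\leq x_{T}/5}(1+F_{T}|x-\uX|)v_{\mu}^{2}$.

\paragraph{The region $x\leq x_{T}/5$.}
Let $\mu\leq q(s_{0})$, so that $q_{T}-\mu\geq0$. Completing the square in \eqref{eq:tail}, we find
\[
\Big(\int n^{2}e^{2(q_{T}-\mu)\theta}d\theta\Big)^{1/2}\leq T^{C}e^{t+(q_{T}-\mu)^{2}t}.
\]
By Lemma \ref{lem:traj} (iii), this becomes
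\[
\Big(\int v_{\mu}^{2}d\theta\Big)^{1/2}\leq T^{C}\exp\Big(p_{T}\big(x-\tfrac14x_{T}\big)+\mu(\theta_{T}-2tq_{T})\Big).
\]
By \eqref{eq:ham} and Lemma \ref{lem:traj} (ii),
\[
\theta_{*}-2sq=2\int_{0}^{s}rp(r)^{2}dr\leq2s^{2}p^{2}\leq Cpx_{*}.
\]
For $\mu$ small enough, the exponent is therefore at most $p_{T}(x-\frac15x_{T})-\frac{1}{40}p_{T}x_{T}$. Integrating in $x$, we obtain
\begin{equation}
S_{\mu}(t)\leq T^{C}e^{-p_{T}x_{T}/20}\leq T^{C}e^{-ct^{3/2}/\sqrt{T}}.\label{eq:source}
\end{equation}

\paragraph{Low motilities.}
Since $\int_{0}^{T}t^{5/6}F_{T}dt=GT^{1/3}$ and $B=o(T^{2/3})$, inequalities \eqref{eq:gron} and \eqref{eq:source} imply $\|v_{\mu}(t)\|\leq e^{o(T)}$. Fix $\delta\in(0,s_{0})$ and a small $\mu\in(0,\delta\eta_{*})$. For $\theta\leq(1-\delta)\theta_{T}$, we have $v_{0}\leq v_{\mu}e^{-\mu(\delta\eta_{*}-\mu)t}$. Thus
\begin{equation}
\iint_{\theta\leq(1-\delta)\theta_{T}}v_{0}^{2}\leq e^{-cT}\qquad\text{for }\delta T\leq t\leq s_{0}T.\label{eq:lowtheta}
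\end{equation}

\paragraph{The Airy eigenvalue.}
Let $a(N)$ be the bottom of the spectrum of $-\partial_{zz}+z\one_{z>0}+N\one_{z<0}$ on $\R$. By compactness of the minimizers, $a(N)\to a_{1}$ as $N\to+\infty$. Set $\theta_{1}=(1-\delta)\theta_{T}$. By scaling, the bottom of the spectrum of $-\theta_{1}\partial_{xx}+\mathcal{V}$ is
\[
\theta_{1}^{1/3}F_{T}^{2/3}a(N),\qquad N=\tfrac{1}{12}\theta_{1}^{-1/3}F_{T}^{-2/3},
\]
and $N\geq cT^{2/3}$ for $\delta T\leq t<s_{0}T$. We use this in \eqref{eq:gron} for each $\theta\geq\theta_{1}$, and \eqref{eq:lowtheta} for the other traits. With \eqref{eq:source}, we obtain, for $T$ large and $\delta T\leq t<s_{0}T$,
\[
\frac12\frac{d}{dt}\|v_{0}\|^{2}\leq\Big((\beta+B)t^{5/6}F_{T}-(1-\delta)a_{1}\theta_{T}^{1/3}F_{T}^{2/3}\Big)\|v_{0}\|^{2}+e^{-cT}.
\]
On $[t_{0},\delta T]$ we simply drop the double integral in \eqref{eq:gron}. We apply Gronwall's lemma and then let $\delta\to0$. By the definition \eqref{eq:beta} of $\kappa$ and $\beta$, this gives
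\[
\ln\|v_{0}(T)\|\leq\big((\beta+B)G-\kappa+o(1)\big)T^{1/3}=\big(GB-p_{1}\beta+o(1)\big)T^{1/3}.
\]

\paragraph{Back to the total population.}
At the final time, $v_{0}=n\exp(p_{1}(x-\alpha T^{3/2})/\sqrt{T})$. By \eqref{eq:lip}, $\rho(T,\cdot)\geq1/(2T)$ within distance $1/T$ of $\oX(T)$. By \eqref{eq:tail} and the Cauchy-Schwarz inequality, the integral of $n(T)^{2}$ over this strip is at least $T^{-C}$. Therefore
\[
p_{1}\big(e^{+}(T)-\beta\big)T^{1/3}\leq\ln\|v_{0}(T)\|+C\ln T,
\]
which proves \eqref{eq:upper}.
\end{proof}

\subsection{The lower bound \eqref{eq:lower}}\label{subsec:lower}

We first carry mass along a barrier that lies ahead of $\oX$. We then let it grow in a window that moves at about the final speed of the reference trajectory.

\begin{proof}[Proof of \eqref{eq:lower}]
Write $B=B_{k}$ and $b=B-\beta$. Suppose by contradiction that, along a subsequence,
\begin{equation}
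e^{-}(t_{k})\geq\frac{G}{p_{1}}B+\delta(1+B)\qquad\text{for some }\delta>0.\label{eq:contra}
\end{equation}
Let $\eps>0$ be small, depending on $\delta$.

\paragraph{Mass on the barrier.}
Let $T\leq t_{k}$ with $T/t_{k}\to1$. Set $h(t)=\min(bt^{5/6},t^{3/2})$. Then $h(t_{0})$ is bounded, $h(T)=bT^{5/6}$ for $k$ large, and $\oX\leq x_{T}+h$ on $[t_{0},T]$. An integration by parts gives
\[
\int_{t_{0}}^{T}p_{T}\dot{h}\,dt\leq C+p_{T}(T)h(T)+b\int_{t_{0}}^{T}t^{5/6}F_{T}\,dt\leq C+b(p_{1}+G)T^{1/3}.
\]
Splitting the next integral at $t=b_{+}^{3/2}$, we also find
\[
\int_{t_{0}}^{T}\frac{\dot{h}^{2}}{t}dt\leq C(1+B)^{3/2}=o\big((1+B)T^{1/3}\big).
\]
Since $\kappa=\beta(p_{1}+G)$, Lemma \ref{lem:carry} provides, at time $T$ and near $x_{1}=\alpha T^{3/2}+bT^{5/6}$, a mass $m_{T}$ with
\begin{equation}
\ln m_{T}\geq-\big((p_{1}+G)B+2\eps(1+B)\big)T^{1/3}.\label{eq:seed}
\end{equation}

\paragraph{Saturation.}
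By Lemma \ref{lem:traj}, $1-\eta_{*}p_{1}^{2}=p_{1}(c_{*}-2p_{1}\eta_{*})>0$. In Lemma \ref{lem:window} we take $P=p_{1}$, numbers $\eta_{-}<\eta_{*}<\eta_{+}$ close to $\eta_{*}$, and a neighborhood $J$ of $\eta_{*}$. With $v=2p_{1}\eta_{-}<c_{*}$, we can then choose
\[
r>(1-\eps)p_{1}(c_{*}-v).
\]
Fix $(t,\xi)\in\R^{2}$, and consider the point $(T',x')=(t_{k}+t,\,\uX(t_{k})+\sqrt{t_{k}}\,\xi)$. It lies behind the curve $t'\mapsto\alpha t'^{3/2}+bt'^{5/6}$, at a distance equivalent to $(B+e^{-}(t_{k}))t_{k}^{5/6}=o(t_{k}^{3/2})$. For times equivalent to $t_{k}$, this curve has slope $(c_{*}+o(1))\sqrt{t_{k}}$. By the intermediate value theorem, there is $T<t_{k}$ such that
\[
x'=\alpha T^{3/2}+bT^{5/6}+v\sqrt{T}(T'-T),\qquad T'-T=(1+o(1))\frac{B+e^{-}(t_{k})}{c_{*}-v}\,T^{1/3}=o(T).
\]
By \eqref{eq:contra}, for $k$ large,
\[
r(T'-T)\geq(1-\eps)\big((p_{1}+G)B+p_{1}\delta(1+B)\big)T^{1/3}.
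\]
If $\eps$ is small enough, \eqref{eq:seed} thus gives $m_{T}\geq Te^{-r(T'-T)}$.

Along the segment from $(T,x_{1})$ to $(T',x')$, time is equivalent to $T$ and position to $\alpha T^{3/2}$. By Proposition \ref{prop:lead} and \eqref{eq:offZ}, the traits with $\theta/T\notin J$ are negligible near this segment. Lemma \ref{lem:window} therefore yields $\rho(T',x')\geq c$ for $k$ large, with $c$ independent of $(t,\xi)$. Any local limit at $(t_{k},\uX(t_{k}))$ is then bounded below by $c$, hence identically $1$ by \eqref{eq:liouville}. This contradicts $\rho(t_{k},\uX(t_{k}))=\frac34$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Set $\bar{e}=\max(e^{+},e^{-},0)$. This function is locally bounded on $[t_{0},+\infty)$, and $\bar{e}(t)=o(t^{2/3})$. Suppose that it is unbounded. Then there are times $t_{k}\to+\infty$ such that $B_{k}=\sup_{[t_{0},t_{k}]}\bar{e}$ tends to $+\infty$ and $\bar{e}(t_{k})/B_{k}\to1$. Since $B_{k}=o(t_{k}^{2/3})$, the implications \eqref{eq:upper} and \eqref{eq:lower} give $1\leq G/p_{1}$. This contradicts Lemma \ref{lem:traj} (iv).

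Hence $\ell=\limsup_{t\to+\infty}\bar{e}(t)$ is finite. Given $B>\ell$, we enlarge $t_{0}$ so that $\bar{e}\leq B$ on $[t_{0},+\infty)$. Then \eqref{eq:upper} and \eqref{eq:lower} give $\ell\leq GB/p_{1}$. Letting $B\searrow\ell$, we find $\ell=0$.

The first limit in \eqref{eq:result} now follows from the definition of $\oX$. The definition of $\uX$ gives $\rho\geq\frac34$ on $[\frac15\alpha t^{3/2},X(t)-\frac{\eps}{2}t^{5/6}]$ for $t$ large. By \eqref{eq:liouville}, $\rho\to1$ uniformly on $[\frac12\alpha t^{3/2},X(t)-\eps t^{5/6}]$. Proposition \ref{prop:lead} covers the rest of the interval in the second limit. The statement on the level $\mu$ follows from the continuity of $\rho$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABR} M. Alfaro, H. Berestycki and G. Raoul, \emph{The effect of climate shift on a species submitted to dispersion, evolution, growth, and nonlocal competition}, SIAM J. Math. Anal., 49 (2017).

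\bibitem{ACR} M. Alfaro, J. Coville and G. Raoul, \emph{Travelling waves in a nonlocal reaction-diffusion equation as a model for a population structured by a space variable and a phenotypic trait}, Comm. Partial Differential Equations, 38 (2013).

\bibitem{BCMV} O. B\'enichou, V. Calvez, N. Meunier and R. Voituriez, \emph{Front acceleration by dynamic selection in Fisher population waves}, Phys. Rev. E, 86 (2012).

\bibitem{BMR} N. Berestycki, C. Mouhot and G. Raoul, \emph{Existence of self-accelerating fronts for a non-local reaction-diffusion equations}, preprint (2015).

\bibitem{BCM} E. Bouin, V. Calvez, N. Meunier, S. Mirrahimi, B. Perthame, G. Raoul and R. Voituriez, \emph{Invasion fronts with variable motility: phenotype selection, spatial sorting and wave acceleration}, C. R. Math. Acad. Sci. Paris, 350 (2012).

\bibitem{BHRlog} E. Bouin, C. Henderson and L. Ryzhik, \emph{The Bramson logarithmic delay in the cane toads equations}, Quart. Appl. Math., 75 (2017), pp. 599--634.

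\bibitem{BHR} E. Bouin, C. Henderson and L. Ryzhik, \emph{Super-linear spreading in local and non-local cane toads equations}, J. Math. Pures Appl., 108 (2017), pp. 724--750.

\bibitem{BHRnl} E. Bouin, C. Henderson and L. Ryzhik, \emph{The Bramson delay in the non-local Fisher-KPP equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire, 37 (2020).

\bibitem{Bra} M. Bramson, \emph{Convergence of solutions of the Kolmogorov equation to travelling waves}, Mem. Amer. Math. Soc., 44 (1983).

\bibitem{CHMT} V. Calvez, C. Henderson, S. Mirrahimi and O. Turanova, with a numerical appendix by T. Dumont, \emph{Non-local competition slows down front acceleration during dispersal evolution}, Ann. H. Lebesgue, 5 (2022), pp. 1--71. Theorem numbers refer to arXiv:1810.07634.

\bibitem{Dav} E. B. Davies, \emph{Explicit constants for Gaussian upper bounds on heat kernels}, Amer. J. Math., 109 (1987).

\bibitem{DZ} A. Dembo and O. Zeitouni, \emph{Large Deviations Techniques and Applications}, 2nd ed., Springer, 1998.

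\bibitem{FZ} M. Fang and O. Zeitouni, \emph{Slowdown for time inhomogeneous branching Brownian motion}, J. Stat. Phys., 149 (2012).

\bibitem{FS} P. L. Ferrari and H. Spohn, \emph{Constrained Brownian motion: fluctuations away from circular and parabolic barriers}, Ann. Probab., 33 (2005).

\bibitem{Fre} M. Freidlin, \emph{Limit theorems for large deviations and reaction-diffusion equations}, Ann. Probab., 13 (1985).

\bibitem{GG} L. Girardin and Q. Griette, \emph{A Liouville-type result for non-cooperative Fisher-KPP systems and nonlocal equations in cylinders}, arXiv:1912.06389.

\bibitem{HR} F. Hamel and L. Roques, \emph{Fast propagation for KPP equations with slowly decaying initial conditions}, J. Differential Equations, 249 (2010).

\bibitem{MZ} P. Maillard and O. Zeitouni, \emph{Slowdown in branching Brownian motion with inhomogeneous variance}, Ann. Inst. H. Poincar\'e Probab. Stat., 52 (2016).

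\bibitem{Nash} J. Nash, \emph{Continuity of solutions of parabolic and elliptic equations}, Amer. J. Math., 80 (1958).

\bibitem{NRR} J. Nolen, J.-M. Roquejoffre and L. Ryzhik, \emph{Power-like delay in time inhomogeneous Fisher-KPP equations}, Comm. Partial Differential Equations, 40 (2015).

\bibitem{Pel} G. Peltier, \emph{Accelerating invasions along an environmental gradient}, arXiv:1903.00218.

\bibitem{SX} H. Shu and D. Xiao, \emph{Fastest-species selection in critical multispecies competition-diffusion systems via an entropy approach}, arXiv:2608.24253.

\end{thebibliography}

\end{document}
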